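# Selmer moments for the family of all elliptic curves over $\mathbb F_q(t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n$ be prime to $6$. We prove that each moment of the $n$-Selmer group, averaged over all elliptic curves over $\mathbb F_q(t)$ ordered by height, has the value conjectured by Bhargava, Kane, Lenstra, Poonen and Rains, for every fixed sufficiently large $q$ prime to $6n$. In particular, the average size of $\mathrm{Sel}_n$ is the sum of the divisors of $n$. We also show that, for large fixed $q$, the proportions of curves of rank $0$ and of rank $1$ are both close to $1/2$.

## 1. Introduction

In [PR, BKLPR], the group $\mathrm{Sel}_nE$ is modelled as the intersection of two random maximal isotropic direct summands of a large quadratic module. Gillibert, Gillibert, Gillibert and Ranieri [GGGR] completed the arithmetic justification of this model: for 100% of curves, $\mathrm{Sel}_nE$ is an intersection of two direct summands of adelic cohomology. The underlying question is whether Selmer groups are distributed as the model predicts. In terms of moments, the prediction is that $\#\mathrm{Surj}(\mathrm{Sel}_nE,H)$ has average $\#\mathrm{Sym}^2H$ [EL, Proposition 2.3.1].

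Let $q$ be prime to $6$. The *height* of $E/\mathbb F_q(t)$ is the least $d$ such that $E$ has an equation $y^2=x^3+A(t)x+B(t)$ with $\deg A\le4d$ and $\deg B\le6d$. Let $\mathcal E_{q,d}$ be the set of isomorphism classes of height $d$.

**Theorem A.** *Let $n$ be prime to $6$ and let $H$ be a finite $\mathbb Z/n$-module. There are $C,d_0,\eta>0$, depending only on $n$ and $H$, such that for all $q$ prime to $6n$ and all $d\ge d_0$,*
$$\Big|\frac1{\#\mathcal E_{q,d}}\sum_{E\in\mathcal E_{q,d}}\#\mathrm{Surj}(\mathrm{Sel}_nE,H)-\#\mathrm{Sym}^2H\Big|\le C^dq^{-\eta d}.$$

So the conjectured moment holds, with a power saving, for every fixed $q>C^{1/\eta}$ prime to $6n$. Summing over cyclic $H$ shows that the average of $\#\mathrm{Sel}_nE$ is exactly $\sum_{m\mid n}m$ once $q$ is large in terms of $n$.

**Theorem B.** *Let $q$ (prime to $6$) and $d$ tend to infinity, at arbitrary relative rates.*

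1. *The proportions of $E\in\mathcal E_{q,d}$ of analytic rank $0$ and of analytic rank $1$ both tend to $1/2$. The average Mordell–Weil rank tends to $1/2$. The proportion satisfying the Birch and Swinnerton-Dyer conjecture tends to $1$.*
2. *For a fixed prime $\ell\ge5$, with $q$ prime to $\ell$, the proportion with $\dim\mathrm{Sel}_\ell E=r$ tends to the Poonen–Rains value $\prod_{j\ge0}(1+\ell^{-j})^{-1}\prod_{j=1}^r\ell/(\ell^j-1)$.*

For example, for every sufficiently large fixed $q$ prime to $6$, at least 99% of all elliptic curves over $\mathbb F_q(t)$ have rank at most one and satisfy the Birch and Swinnerton-Dyer conjecture.

**Previous results.**

- For all elliptic curves over a fixed field, the average size of $\mathrm{Sel}_n$ was known for $n\le5$. This is due to Bhargava–Shankar over $\mathbb Q$ [BS] and Bhargava–Shankar–Wang over global fields [BSW], after function field work of de Jong [dJ] and Hồ–Lê Hùng–Ngô [HLN]. The resulting bound for the average rank is $1.05$, improved to $0.885$ over $\mathbb Q$. The second moment of $\#\mathrm{Sel}_2$ over $\mathbb Q$ is bounded in [BSS].
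- Landesman [La] and Feng–Landesman–Rains [FLR] treat general $n$, but let $q\to\infty$ *first*, with the height fixed.
- For the quadratic twists of a single curve, see Smith [Sm], Ellenberg–Landesman [EL] and Landesman–Levy [LL2]. The last paper proves the analogue of Theorem A for such families.

To my knowledge, Theorem A gives the first case with $n>5$ for the family of all elliptic curves over any global field. The threshold for $q$ depends on $H$, so we do not obtain the whole distribution over one fixed field. We do not treat the primes $2$ and $3$.

**Method.** Selmer elements are points of an étale space $X$ over the space of Weierstrass equations, a variant of the space in [La]. It is not a Hurwitz space, so known stability theorems do not apply to it. We compute its low-degree cohomology in three steps.

1. A Lefschetz theorem detects this cohomology near surfaces with many deep singularities.
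2. A pigeonhole argument at each singularity and the Künneth formula then detect it on surfaces with many fibres of type $\mathrm I_0^*$.
3. Those surfaces move in quadratic twist families, where Hurwitz space methods apply.

**Conventions.** Put $k=\overline{\mathbb F}_q$ and $p=\operatorname{char}k$. Cohomology is geometric, with $\mathbb Q_\lambda$-coefficients ($\lambda\neq p$) unless others are shown. Finite homotopy limits are taken in the enhanced derived category. Until §8, $H\ne0$ has exponent $n$. We put $M=(\mathbb Z/n)^2\otimes H$. Constants depend only on $H$, and $d$ is large in terms of $H$.

## 2. The Selmer space

### 2.1. Weierstrass equations

Let $P=H^0(\mathbb P^1,\mathcal O(4d)\oplus\mathcal O(6d))$, of dimension $N=10d+2$. The jets of $(A,B)$ along a divisor of degree at most $4d+1$ can be prescribed freely. For $s=(A,B)$, put $\Delta=4A^3+27B^2$, and let $\rho(s)$ be $12d$ minus the number of simple zeros of $\Delta$ on $\mathbb P^1$. Let $P^\circ$ be the open set where $\rho\le d$.

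**Lemma 2.1.** *For $1\le b\le d$, the locus $\rho\ge3b$ has codimension at least $2b/3$, and has at most $C^dq^{N-2b/3}$ points over $\mathbb F_q$.*

*Proof.* The condition $t^e\mid\Delta$ on $(A,B)\bmod t^e$ has codimension at least $5e/6$. Indeed, either $\operatorname{ord}A\ge e/3$ and $\operatorname{ord}B\ge e/2$, or the orders are $(2\gamma,3\gamma)$ with $6\gamma<e$. In the second case the codimension is $5\gamma+(e-6\gamma)$.

If $\rho\ge3b$, then $\Delta=g^2h$ for a form $g$ of degree $b$. This has codimension at least $5b/3-b$. The equation $\Delta=g^2h$ consists of $12d+1$ cubic equations, so Bézout's theorem gives the point count. ∎

**Lemma 2.2.** *For $s\in P^\circ$, the geometric monodromy group $\Gamma$ of $E_s[n]$ is $\mathrm{SL}_2(\mathbb Z/n)$.*

*Proof.* Suppose that $\pm\Gamma$ has index $\iota>1$. The two elementary unipotent matrices generate $\mathrm{SL}_2(\mathbb Z/n)$, so they fix disjoint sets of cosets, of equal size. Hence the modular curve of $\pm\Gamma$ has at most $\iota/2$ cusps of width one. The $j$-map factors through this curve and has degree at most $12d$, so it has at most $6d$ simple poles. But it has at least $11d$. Thus $\Gamma$ has index at most two, and so contains both unipotents, which have odd order. ∎

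### 2.2. Prescribing the bad fibres

Call the Kodaira types $\mathrm I_0,\dots,\mathrm I_4,\mathrm{II},\mathrm{III},\mathrm{IV},\mathrm I_0^*$ *mild*. Mildness is an open condition: it says that the Weierstrass surface is smooth along the fibre or has a singularity $A_1,A_2,A_3$ or $D_4$. Specifying a Kodaira type always includes minimality of the equation.

A *datum* $\kappa$ consists of a finite set of places $\Sigma\ni\infty$ and a Kodaira type at each, which is non-mild except possibly at $\infty$. Places of type $\mathrm I_\nu$ with $\nu\ge5$ are called *marked*. At these, $\kappa$ also specifies a square class $\epsilon_v$ in the residue field. Let $|\kappa|=\sum_{v\in\Sigma}\deg v\cdot\operatorname{ord}_v\Delta$. We assume $|\kappa|\le d$.

Let $Y=Y_\kappa$ parametrize $s\in P^\circ$ with the given types on $\Sigma$ and mild types elsewhere, together with a *marking*: a square root of $6\epsilon_vB(v)$ at each marked place. Geometrically, a marking chooses a branch of each corresponding nodal fibre. Arithmetically, $\epsilon_v$ prescribes split or nonsplit reduction. By independence of jets, $Y$ is smooth of pure dimension at least $N-|\kappa|$. It is quasi-finite over $P$.

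Let $\mathcal S\to P^\circ$ be the family of Weierstrass surfaces. Over $Y$, the singularity at a marked place is étale locally $uv=t^\nu$. Resolve these singularities minimally to obtain $\widetilde{\mathcal S}\to Y$.

A superscript $-$ denotes the $(-1)$-eigenspace of $y\mapsto-y$. Let $W$ be the minus part of the free $\mathbb Z/n$-module on the exceptional curves. The marking makes $W$ geometrically constant, and Frobenius $\mathrm{Fr}$ acts on it by signed permutations.

### 2.3. The Selmer sheaf

Let $\mathcal V_0$ on $P^\circ$ and $\mathcal V$ on $Y$ be the direct image sheaves with stalks
$$\mathcal V_{0,s}=H^2(\mathcal S_s,H(1))^-,\qquad\mathcal V_s=H^2(\widetilde{\mathcal S}_s,H(1))^-.$$
Let $\mathcal F_s$ be the first direct image of $H(1)$ under $\mathcal S_s\to\mathbb P^1$. It is generically $E_s[n]\otimes H$, and
$$H^{i+1}(\mathcal S_s,H(1))^-=H^i(\mathbb P^1,\mathcal F_s).$$
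By Lemma 2.2 this vanishes for $i\ne1$. Consequently there is an exact sequence on $Y$
$$0\to\mathcal V_0\to\mathcal V\to\mathrm{Hom}(W,H)\to0.\tag{1}$$
The vanishing holds for every coefficient module. Hence $V_s=H^2(\widetilde{\mathcal S}_s,\mu_n)^-$ is free and $\mathcal V_s=V_s\otimes H$.

We use Deligne's theorem on vanishing cycles for isolated singularities over a general base [Sa, Proposition 2.8]. Consider a Weierstrass family with isolated singularities over a strictly henselian base with closed point $z$. For each singular point $x\in\mathcal S_z$, let $\mathcal W_x$ be the second direct image of $H(1)$ from the strict henselization at $x$. This sheaf is constructible, commutes with local base change, and is lisse where the local surface is smooth. The vanishing cycles lie in degree two, so there is an exact sequence
$$0\to\mathcal V_{0,z}\to\mathcal V_0\to\bigoplus_x\mathcal W_x\to H^2(\mathbb P^1,\mathcal F_z),\tag{2}$$
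whose outer terms are constant. In particular, specialization maps of $\mathcal V$ are injective. Its étalé space $X^{\rm all}$ is therefore a separated étale $Y$-scheme.

The remaining singularities of $\widetilde{\mathcal S}_s$ have root lattices of discriminant prime to $n$. Resolving them only adds to $H^2$ an orthogonal summand spanned by exceptional curves. The Gysin sequence thus gives
$$0\to W\otimes H\to\mathcal V_s\to H^1(k(t),E_s[n]\otimes H)\qquad(s\in Y(k)).$$

Call $\varphi\in\mathcal V_s=\mathrm{Hom}(H^\vee,V_s)$ *generic* if $H^\vee\to V_s/W$ is injective. Since $W$ is a lisse subsheaf, the generic classes form an open and closed subscheme $X\subset X^{\rm all}$.

A class $\varphi$ defines a torsor with monodromy in $M\rtimes\mathrm{SL}_2(\mathbb Z/n)$. The translations in its monodromy group have the form $(\mathbb Z/n)^2\otimes H'$. Its class dies modulo $H'$, because the central element $-1$ kills the relevant cohomology of $\mathrm{SL}_2(\mathbb Z/n)$. Hence $\varphi$ is generic if and only if the monodromy is transitive on $M$, and in that case the monodromy is the whole group.

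Identify $\mathrm{Sym}^2H$ with the symmetric tensors in $H\otimes H$. The cup square and (1) define an étale map over $\mathbb F_q$,
$$X\longrightarrow\widehat Y:=Y\times\mathrm{Sym}^2H\times\mathrm{Hom}(W,H).$$

**Lemma 2.3.** *For $s\in Y(\mathbb F_q)$, we have $\mathrm{Sel}_nE_s=V_s^{\rm Fr}/W^{\rm Fr}$ and*
$$\#X_s(\mathbb F_q)=\#\mathrm{Surj}(\mathrm{Sel}_nE_s,H)\cdot\#\mathrm{Hom}(W,H)^{\rm Fr}.$$

*Proof.* Let $\mathcal T/\mathbb F_q$ be the minimal regular surface. By Hochschild–Serre, the minus part of its arithmetic $H^2$ with coefficients $\mu_n$ equals the Frobenius invariants of the geometric one. Compare the Kummer sequences of $\mathcal T$ and $E_s$. We have $\mathrm{Br}(\mathcal T)\cong\text{Ш}(E_s)$ [Gr, §4], and $\mathrm{Pic}\,\mathcal T\to\mathrm{Pic}\,E_s$ is surjective with kernel generated by vertical divisors. After removing the extra summand described above, we get
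$$0\to W^{\rm Fr}\to V_s^{\rm Fr}\to\mathrm{Sel}_nE_s\to0.$$
The module $W^{\rm Fr}$ is free, hence injective, so this splits. The count is therefore $\#\mathrm{Inj}(H^\vee,\mathrm{Sel}_nE_s)\cdot\#(W^{\rm Fr}\otimes H)$, which is the stated number. ∎

Our main geometric result is the following.

**Theorem 2.4.** *There is $\varepsilon\in(0,1)$ such that, for $|\kappa|\le\varepsilon d$, the map $H^i(\widehat Y)\to H^i(X)$ is an isomorphism for all $i\le\varepsilon d$.*

## 3. Hurwitz spaces of a punctured disc

We need a stable range independent of the number of punctures. We deduce it from the unpunctured case. The result is a variant of those in [EL, LL2]. Step 2 of the proof adapts a null-homotopy of Landesman and Levy, and Step 3 adapts the averaging argument of Etingof and Graña [EG]. Homology in this section is rational.

Let $c\subset\mathrm{Aff}(M)$ be the set of reflections $x\mapsto2u-x$. They generate $G=M\rtimes\{\pm1\}$. Let $T_1,\dots,T_b$, with $b\ge1$, be finite right $G$-sets with *monodromy* maps $\xi\mapsto\bar\xi\in\mathrm{Aff}(M)$ satisfying $\overline{\xi^g}=g^{-1}\bar\xi g$. Assume that the linear part of $\bar\xi$ is constant on each $T_v$, and let $\Gamma$ be generated by these linear parts. For $x\in c$ put $\bar x=x$. Write ${}^gx=gxg^{-1}$ and $x^g=g^{-1}xg$.

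Let $D^\circ$ be a disc with $b$ punctures and a boundary base point. Let $\mathrm{Hur}_a\to\mathrm{Conf}_a(D^\circ)$ be the cover with fibre $c^a\times\prod T_v$ given by the Hurwitz rules. That is, a moving point labelled $x$ passes a point or puncture labelled $y$ by
$$(y,x)\mapsto(x,y^x)\ \text{ in front},\qquad(y,x)\mapsto({}^{\bar y}x,y)\ \text{ behind}.$$
The ordered product $\Pi$ of the monodromies is constant on each component, and so is the group they generate. Call the component *transitive* if that group is transitive on $M$.

**Proposition 3.1.** *There is $C_1$, depending only on $M$, such that for $a\ge C_1(i+1)$:*

1. *Every transitive component has the same $H_i$ as $\mathrm{Conf}_a(D^\circ)$.*
2. *At most $\#(\wedge^2M)_\Gamma$ transitive components have a given $\Pi$ and given $G$-orbits of puncture labels.*

We use two theorems about the unpunctured spaces $\mathrm{Hur}^0_r$.

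- **Landesman–Levy** [LL1, §1.4]. There are $I,J$, depending only on $M$, such that for $r>Ii+J$ every component of $\mathrm{Hur}_r^0$ maps isomorphically on $H_i$ to the configuration space of the disc. That homology is $\mathbb Q$ for $i=0,1$ and zero otherwise.
- **Conway–Parker** [Wo, Theorem 3.1]. For nonempty $c'\subset c$ closed under conjugation by its own elements, let $\widetilde G(c')$ have generators $c'$ and relations $xy=y\,x^y$. For large $r$, the components whose labels generate $c'$ correspond bijectively to the elements of degree $r$ in $\widetilde G(c')$.

*Proof. Step 1: a complex of words.* Place the punctures on a ray running from the first puncture to the boundary, and filter by the number $e$ of moving points on the ray. The complement of the ray is a disc. We obtain a spectral sequence
$$E^1_{e,j}=H_j(\mathrm{Hur}^0_{a-e})\otimes\mathbb Q[\text{words}]\Rightarrow H_{e+j}(\mathrm{Hur}_a).$$
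Here a word has the form $\xi_1w_1\cdots\xi_bw_b$, where $\xi_v\in T_v$ and the $w_v$ contain $e$ letters of $c$ in total. In the range we need, Landesman–Levy shows that the rows $j=0,1$ are isomorphic complexes and that the other rows vanish.

Filter the row $j=0$ by the subset $c'$ generated by the labels in the disc. By Conway–Parker, the graded piece $K(c')$ has, in our range, a basis of pairs $(r;w)$ with $r\in\widetilde G(c')$. We use this description for all $a$ at once. The differential is the alternating sum, over the letters $x\in c$ of $w=w'xw''$, of the differences of faces
$$(rx;\,w'^{\,x}w'')-(r\cdot{}^{\bar w'}x;\,w'w'').$$
Here $\bar w'$ is the product of the monodromies in $w'$. A face is zero if the letter appended to $r$ is not in $c'$.

The complex splits according to $\Pi$. Appending $u\in c'$ to the end of the word gives a homotopy of chain maps
$$\big[(r;w)\mapsto(ru;w^u)\big]\ \simeq\ \big[(r;w)\mapsto({}^\Pi u\cdot r;w)\big],\tag{3}$$
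where the right side is zero if ${}^\Pi u\notin c'$.

*Step 2: for $c'\ne c$, the transitive part is acyclic.* The set $c'$ consists of the reflections in the points of a proper coset in $M$. If $\Pi$ does not normalize $c'$, choose $u$ with ${}^\Pi u\notin c'$. Then (3) makes an isomorphism null-homotopic, so this summand is acyclic.

Suppose that $\Pi$ normalizes $c'$. Consider the summand spanned by words with some letter not normalizing $c'$. It contains the transitive part as a summand. Write $w=w'zw''$, where $z$ is the last such letter. Then $\bar w'\bar z$ normalizes $c'$ and $\bar w'$ does not.

If $z\in c$, both its faces vanish. Indeed $z\notin c'$, and ${}^{\bar w'}z\in c'$ would force $\bar w'$ to normalize $c'$. Faces in $w''$ shorten $w''$, and faces in $w'$ leave $zw''$ unchanged. Filtering by the length of $w''$ therefore gives a sum of complexes of prefixes $(r;w')$ whose products do not normalize $c'$. These are acyclic by the first case.

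*Step 3: the case $c'=c$.* Write $\widetilde G=\widetilde G(c)$, and write $K^b$ for the complex with $b$ punctures, so that $K^0=\mathbb Q[\widetilde G]$. For $x=(r;w)$, put $\gamma x=(\gamma r;w)$ and $x\gamma=(r\gamma;w^\gamma)$. The formula
$$\theta_\gamma(x)=({}^\Pi\gamma)^{-1}x\gamma$$
defines a right action of $\widetilde G$ preserving $a$ and $\Pi$. By (3) it is trivial on homology. The element $u^2\in\widetilde G$ is central and independent of $u\in c$, and $\theta$ factors through the finite group $\widetilde G/\langle u^2\rangle$. We may therefore pass to coinvariants.

The two faces of a final letter $z\in c$ differ by $\theta_z$, so they cancel in the coinvariants. Sorting words by their final letter gives
$$H_i(K^b)=\big(H_{i-1}(K^b)\otimes\mathbb Q[c]\big)_\theta\oplus\big(H_i(K^{b-1})\otimes\mathbb Q[T_b]\big)_\theta.$$
These are left $\widetilde G$-modules graded by $(a,\Pi)$. By (3), the action on either tensor product is
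$$\theta_\gamma(x\otimes\xi)=({}^{\Pi\bar\xi}\gamma)^{-1}({}^\Pi\gamma)x\otimes\xi^\gamma,$$
where $\Pi$ is the product for $x$. So it depends only on the graded module structure of the first factor.

The map $x\otimes z\mapsto xz$ identifies the first summand with $H_{i-1}(K^b)$. Indeed, it is $\theta$-invariant and bijective for each fixed $z$, and $G$ is transitive on $c$. By induction, $H_i(K^b)$ is a sum of $\binom{i+b-1}{i}$ copies of $H_0(K^b)$.

It follows that the $i$th Betti number of the transitive part is at most its number of components times the coefficient of $z^i$ in $(1+z)/(1-z)^b$. That coefficient is $\dim H_i(\mathrm{Conf}_a(D^\circ))$, because in this range the configuration space has the homology of $\Omega_0^2S^2\times(\Omega S^2)^b$ [Mc, Se]. By transfer, each component has at least this much homology. This proves (1).

*Step 4: components.* The transitive components are the classes of the elements $(r;\xi_1\cdots\xi_b)$ in $H_0(K^b)$. Applying $\theta_\gamma$ to a prefix $(r;\xi_1\cdots\xi_v)$ does not change the class. Doing so for $v=b,\dots,1$ moves each $\xi_v$ to a chosen representative of its orbit.

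Then $a$ and $\Pi$ determine $r$ up to the kernel $Z_0$ of $\widetilde G/\langle u^2\rangle\to G$. This kernel is central and lies in the commutator subgroup. It is therefore an equivariant quotient of $H_2(G,\mathbb Z)=\wedge^2M$. Finally, for $\gamma\in Z_0$, applying $\theta_\gamma$ to a prefix with product $\Pi_v$ multiplies $r$ by $({}^{\Pi_v}\gamma)^{-1}\gamma$. So only the class in $(Z_0)_\Gamma$ matters. ∎

## 4. Quadratic twists

Let $a\le d/100$ be even and large in terms of $H$. For $S\subset\{1,\dots,3a\}$, let $Y_S\subset Y\times\mathbb A^{3a}$ consist of those $(s,\tau)$ for which the $\tau_j$ with $j\in S$ are distinct points outside $\Sigma$ where $s$ has type $\mathrm I_0^*$. Let $X_S$ and $\widehat Y_S$ be the pullbacks of $X$ and $\widehat Y$. Put
$$C_S=\mathrm{cone}\big(R\Gamma(\widehat Y_S)\to R\Gamma(X_S)\big).$$
Restriction gives maps $C_S\to C_{S'}$ for $S\subset S'$.

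**Proposition 4.1.** *Let $S_0\subset S$ have $a$ elements. For $i\le a/C_1-3$, the group $H^i(C_S)$ has no nonzero invariants under the symmetric group $\mathfrak S(S_0)$.*

*Proof.* Put $f=\prod_{j\in S_0}(t-\tau_j)$ and write $(A,B)=(f^2A',f^3B')$. Remembering only $A'$, $B'$ and $(\tau_j)_{j\notin S_0}$ maps $Y_S/\mathfrak S(S_0)$ smoothly, with relative dimension $a$, to the variety of such data. Up to markings, each fibre is $\mathrm{Conf}_a(\mathbb A^1-\{\Delta'=0\})$.

For a smooth map $\pi$ of relative dimension $a$, we have
$$R\pi_*\mathbb Q_\lambda=R\mathcal Hom(R\pi_!\mathbb Q_\lambda(a)[2a],\mathbb Q_\lambda),$$
and the stalks of $R\pi_!\mathbb Q_\lambda(a)[2a]$ compute the homology of the fibres. It therefore suffices to prove that, on each fibre, $X\to\widehat Y$ is an isomorphism on $H_i$ whenever $a\ge C_1(i+1)$.

*Reduction to $\mathbb C$.* By independence of jets, $(A',B')$ lifts to the Witt vectors of $k$ so that the bad fibres and $\infty$ lie along disjoint sections, with constant Kodaira types. The sheaves $\mathcal F$ of the twists are tame, so $\mathcal V$ is lisse on the lifted configuration space. The ordered configuration space has a relative normal crossings compactification. Hence its finite étale covers have the same cohomology in both characteristics, equivariantly for permutations, as in [EVW, §7]. We may thus work over $\mathbb C$.

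*Identification with a Hurwitz space.* Let $\mathcal P$ be the minus part of the derived direct image of $H(1)[1]$ from the partially resolved surface of $(A',B')$ to $\mathbb P^1$. Then $\mathcal V_f=H^1(\mathbb P^1,\mathcal P\otimes\chi_f)$, where $\chi_f$ is the quadratic sheaf of $\sqrt f$, extended by zero.

Take the roots of $f$ in a large disc $D$ with boundary base point $*$, and trivialize $\chi_f$ outside $D$ by $\sqrt f\sim t^{a/2}$. For a finite zero $v$ of $\Delta'$, let $D_v$ be a small disc about $v$. Let $D_\infty$ be the exterior of $D$. Relative to a boundary point $*_v$, put $T_v=H^1(D_v,*_v;\mathcal P)$. Then
$$0\to M/\mathcal F_v\to T_v\to\mathrm{Hom}(W_v,H)\to0,$$
where $W_v$ is the part of $W$ at $v$. Restriction to the boundary circle gives each element an affine monodromy. The group $G$ acts on $T_v$ by translation and sign. If $v$ is marked, we multiply $T_v$ by the set of its two markings, which $-1$ exchanges. In all cases, the $G$-orbits are classified by $\mathrm{Hom}(W_v,H)$.

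By Mayer–Vietoris, a marking together with a framed class in $H^1(\mathbb P^1,*;\mathcal P\otimes\chi_f)$ is the same as a point of $\mathrm{Hur}_a$ and a label $\xi_\infty$ with monodromy $\Pi$. The label $\xi_\infty$ is constant on components. Generic classes correspond to transitive components. By Proposition 3.1(1) and transfer, every component of the fibre of $X$ has the homology of the configuration space in our range. So does every component of the fibre of $\widehat Y$ that it covers.

*Components.* It remains to prove bijectivity on components. Fix the invariant in $\mathrm{Hom}(W,H)$, and fix the marking at $\infty$ if there is one. Each other marking can be changed by moving a root of $f$ around its place. So the fibre of $\widehat Y$ has $\#\mathrm{Sym}^2H$ components with these data.

Changing the framing normalizes $\xi_\infty$, and hence $\Pi$. Proposition 3.1(2) therefore bounds the number of components of the fibre of $X$ by the order of
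$$(\wedge^2M)_{\mathrm{SL}_2}=\Big(\mathrm{Sym}^2H\oplus\big(\mathrm{Sym}^2(\mathbb Z/n)^2\otimes\wedge^2H\big)\Big)_{\mathrm{SL}_2}=\mathrm{Sym}^2H.$$

It is now enough to realize every cup square. Take a disc containing $2g+1$ roots of $f$ and no zero of $\Delta'$. Its boundary monodromy is $-1$, so it contributes an orthogonal summand $H^1(C_g,\mathbb Z/n)\otimes M$ to $\mathcal V_f$, where $C_g$ is the associated curve of genus $g$. This summand lies in $\mathcal V_0$.

In a symplectic basis, replace the component of a class in this summand by $\sum(\alpha_j\otimes m_j+\beta_j\otimes m_j')$, where the $m_j$ generate $M$. The resulting class is generic. Up to a unit, the component contributes to the cup square the symmetrization of $\sum\langle m_j,m_j'\rangle\in H\otimes H$, where the bracket is induced by the Weil pairing. Varying the $m_j'$ gives every symmetric tensor. ∎

## 5. Local structure near a very singular surface

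We will use the *contraction principle* [Sp]: if $\mathbb G_m$ contracts an affine variety to a point, then the cohomology of an equivariant constructible complex equals its stalk at that point.

### 5.1. Independence of the singularities

**Lemma 5.1.** *Let $(\mathcal O,\mathfrak m)$ be strictly henselian, with $6$ invertible. Let $g,g_0\in\mathcal O[x]$ be monic cubics, congruent modulo $\mathfrak m\operatorname{disc}(g)^2$. Then $y^2=g$ and $y^2=g_0$ have $\mathcal O$-isomorphic henselizations at each point of their common closed fibre.*

*Proof.* In $\mathcal O[x]/(g)$, the element $g'(x)$ divides the discriminant. So $g_0(x)\in\mathfrak m\,g_0'(x)^2$. Newton's lemma gives $h\in\mathfrak m[x]$ with $g_0(x+h)=ug$ for a polynomial $u$, and $u\equiv1\bmod\mathfrak m$. Use $(x,y)\mapsto(x+h,\sqrt u\,y)$. ∎

Fix $z=(A_z,B_z)\in P^\circ(k)$, and let $R$ be the strict henselization of $P$ at $z$. Let $\Omega$ consist of the geometric points of $\Sigma$ and the multiple zeros of $\Delta_z$.

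For $\omega\in\Omega$, take a coordinate $t$ centred at $\omega$ and put $\nu_\omega=\operatorname{ord}_\omega\Delta_z$. Let $P_\omega$ be the space of pairs $(\alpha,\beta)$ of polynomials of degree at most $2\nu_\omega$. It carries the local family with coefficients $(A_z+\alpha,B_z+\beta)$.

Near $\omega$, the universal $\Delta$ is a unit times a monic polynomial $\delta\in R[t]$ reducing to $t^{\nu_\omega}$. The remainders of $A-A_z$ and $B-B_z$ on division by $t\delta^2$ define a map
$$\operatorname{Spec}R\to\prod_{\omega\in\Omega}P_\omega.\tag{4}$$
Its differential at $z$ takes jets of order $2\nu_\omega+1$. Since $\sum(2\nu_\omega+1)\le4d+1$, the map is essentially smooth.

The congruence modulo $t\delta^2$ preserves the positions and types of the bad fibres near $\omega$, and it preserves the markings. By Lemma 5.1, the vanishing cycle sheaf at $\omega$ is pulled back from a sheaf $\mathcal W_\omega$ on the strict henselization $\operatorname{Spec}R_\omega$ of $P_\omega$ at $0$. Thus (2) becomes
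$$0\to\mathcal V_{0,z}\to\mathcal V_0\to\bigoplus_{\omega}\mathcal W_\omega\to0\tag{5}$$
on $\operatorname{Spec}R$.

### 5.2. Producing a fibre of type $\mathrm I_0^*$

Fix $m\equiv5\pmod6$ with $m>2\#M$. Call $\omega\notin\Sigma$ *good* for $z$ if $\operatorname{ord}_\omega A_z\ge5m$ and $\operatorname{ord}_\omega B_z=m$.

**Lemma 5.2.** *If $\omega$ is good, every connected component of the étalé space of $\mathcal W_\omega$ contains a point whose local surface has a fibre of type $\mathrm I_0^*$.*

*Proof.* Let $Q$ be the space of monic polynomials $g$ of degree $m$. Let $\mathcal U$ be the sheaf $\mathcal V_0$ for the family $y^2=x^3+g(t)$ of height $(m+1)/6$. Let $Q_1$ be the squarefree locus, and let $Q_3$ be the locus with one triple root and all other roots simple. A triple root gives a fibre of type $\mathrm I_0^*$.

We first show that every component of the étalé space of $\mathcal U$ has a point over $Q_3$. Over $\mathbb C$, a class above $Q_1$ is given by $m$ affine transformations of $M$. They have the same linear part $\zeta$, with $\zeta^2-\zeta+1=0$, so each is determined by its unique fixed point. Since $m>2\#M$, three of them coincide. Hurwitz moves bring these three to the front of the tuple without changing them. The torsor is then trivial over a disc containing the three roots, so its class extends across their collision.

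Over the Witt vectors of $k$, the étalé space is smooth, and it is finite étale over each of $Q_1$ and $Q_3$. As in §4, its components correspond to those of either geometric fibre, as one sees over $Q_1$. A component that has a point over $Q_3$ surjects onto $Q_3$. So the assertion also holds over $k$. By the contraction principle, applied to rescaling of $t$, it holds over the strict henselization $Q^h$ at $g=t^m$.

Now map $Q^h$ to $\operatorname{Spec}R$, and hence to $\operatorname{Spec}R_\omega$, by
$$g\mapsto\big(A_z\,g^5/t^{5m},\ B_z\,g/t^m\big).$$
Near $\omega$ the discriminant is $g^2$ times a unit. By Lemma 5.1 and a rescaling, the local surface is $y^2=x^3+g$. The minus part of the cohomology of the surface $y^2=x^3+t^m$ vanishes, since it is the compactly supported cohomology of a tame sheaf on $\mathbb G_m$ without invariants. So (2) shows that $\mathcal W_\omega$ pulls back to $\mathcal U$.

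Finally, each component of the étalé space of $\mathcal W_\omega$ surjects onto the locus of smooth local surfaces, where $\mathcal W_\omega$ is lisse. That locus contains the image of the generic point of $Q^h$. The component therefore receives a component of the étalé space of $\mathcal U|_{Q^h}$, which has a point over $Q_3$. ∎

### 5.3. A Künneth argument

Let $t_1,\dots,t_{3a}\notin\Sigma$ be distinct multiple zeros of $\Delta_z$. Let $L_S$ be the stalk at $(z,t_1,\dots,t_{3a})$ of the derived direct image of $\mathbb Q_\lambda$ under $X_S\to P\times\mathbb A^{3a}$. The *total fibre* of a cube of complexes is obtained by taking fibres in each direction successively.

**Proposition 5.3.** *Suppose that $J$ is disjoint from $S$ and that $t_j$ is good for all $j\in J$. Then the total fibre of $(L_{S\cup J'})_{J'\subset J}$ lies in degrees $\ge\#J$. The same holds with $\widehat Y$ in place of $X$.*

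*Proof.* It suffices to treat $X^{\rm all}$. Indeed, $X$ and the zero section $Y$ are open and closed in it, and $\widehat Y$ is geometrically a disjoint union of copies of $Y$.

Let $R_j=R_{t_j}$ for $j\in J$, and let $R_0$ be the strict henselization of the product of the remaining factors in (4). Each projection $\pi$ from $\operatorname{Spec}R$ to $\operatorname{Spec}R_j$ or $\operatorname{Spec}R_0$ is local and essentially smooth. So $R\pi_*\pi^*=\mathrm{id}$, also after quasi-finite base change (SGA 4, XV). In particular, an extension of sheaves pulled back by $\pi$ is itself pulled back by $\pi$.

Let $\mathcal V_j\subset\mathcal V_0$ be the preimage of the summand $\mathcal W_{t_j}$ in (5). It is pulled back from $R_j$. Let $X_j$ be its étalé space over the mild locus of $\operatorname{Spec}R_j$.

Let $Y_0\to\operatorname{Spec}R_0$ encode the conditions and markings defining $Y$ at the remaining points of $\Omega$. The sheaf $\mathcal V$ is defined on all of $Y_0\times_{R_0}\operatorname{Spec}R$. Put
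$$\mathcal V'=\ker\Big(\mathcal V\to\bigoplus_{j\in J}\mathcal W_{t_j}\Big).$$
By (1) and (5), this sheaf is pulled back from $Y_0$.

The sum map $\mathcal V'\oplus\bigoplus_j\mathcal V_j\to\mathcal V$ is surjective with finite constant kernel. Hence our cube is a direct summand of the corresponding cube for the étalé space of the source. That space is the pullback under (4) of a product, one of whose factors is $X_j$ for each $j\in J$. The condition imposed on $\tau_j$ involves only the factor $X_j\times\mathbb A^1$. Distinctness of the $\tau_j$ is automatic locally.

By smooth base change and the Künneth formula, the total fibre is the tensor product of a complex in degrees $\ge0$ with the complexes
$$\mathrm{fib}\big(R\Gamma(X_j)\to R\Gamma(X_j^*)\big),\qquad j\in J.$$
Here $X_j^*$ parametrizes points of $X_j$ with a chosen $\mathrm I_0^*$ fibre. The étalé space of $\mathcal V_j$ is regular, and is finite étale and surjective over that of $\mathcal W_{t_j}$. So Lemma 5.2 shows that $H^0(X_j)\to H^0(X_j^*)$ is injective. Each displayed complex therefore lies in degrees $\ge1$. ∎

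## 6. Proof of Theorem 2.4

Let $a$ be the largest even integer at most $d/(100m)$, and assume $|\kappa|\le a/2$. The group $\mathbb G_m$ acts on $P$ with weights $(4,6)$, and this action lifts to $X$ and $\widehat Y$.

**Step 1: a cone of singular surfaces.** Choose distinct $t_1,\dots,t_{3a}\in k$ outside $\Sigma$. Let $P'\subset P$ be the linear subspace where $\operatorname{ord}_{t_j}A\ge5m$ and $\operatorname{ord}_{t_j}B\ge m$ for all $j$. It has codimension $18am$.

By Lemma 2.1, the complement of $P^\circ$ has codimension at least $2d/9-1-18am\ge a$ in $P'$. The conditions that the $t_j$ fail to be good are independent linear conditions on $P'$. So the locus where at least $a$ of them fail also has codimension $a$.

The forms of weight $12$ have no common zero except $0$. Intersecting $P'$ with $\dim P'-a$ general such forms gives a cone $Z$ with the following properties:

- $Z$ is cut out in $P$ by $N-a$ equations.
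- Every $z\in Z-0$ lies in $P^\circ$, and more than $2a$ of the $t_j$ are good for $z$.

Let $F_S$ be the cone of the map between the derived direct images of $\mathbb Q_\lambda$ from $\widehat Y_S$ and from $X_S$ to $P\times\mathbb A^{3a}$, restricted to $Z\times\{(t_1,\dots,t_{3a})\}$. We have compatible maps $C_S\to R\Gamma(Z-0,F_S)$.

**Step 2: Lefschetz.** The complex $F_\emptyset$ is the restriction to $Z$ of the analogous cone $\mathcal K$ on $P$. The contraction principle gives
$$C_\emptyset=R\Gamma(P,\mathcal K)=\mathcal K_0=R\Gamma(Z,F_\emptyset).$$
Direct image under a quasi-finite map is left exact for the perverse $t$-structure, and restriction to a principal divisor lowers perverse degrees by at most one [BBD, 2.2.5, 4.1.10]. Hence
$$\mathcal K\in{}^pD^{\ge\dim Y-1},\qquad F_\emptyset\in{}^pD^{\ge a-|\kappa|-1}.$$
The cohomology of $F_\emptyset$ with supports at $0$ thus lies in degrees $\ge a/2-1$. Therefore
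$$H^i(C_\emptyset)\hookrightarrow H^i(Z-0,F_\emptyset)\qquad(i<a/2-1).\tag{6}$$

**Step 3: passage to twists.** Adjoin the subsets with fewer than $a$ elements one at a time, in decreasing order of size. This exhibits the fibre of
$$F_\emptyset\to\operatorname*{holim}_{\#S\ge a}F_S$$
as an iterated extension of the total fibres of the cubes $(F_{S'})_{S'\supset S}$ with $\#S<a$.

At any $z\in Z-0$, such a cube has more than $a$ good directions. Apply Proposition 5.3 in those directions, losing one degree on passing to the cone. Taking fibres in the other directions does not lower degrees. So each total fibre lies in degrees $\ge a$ on $Z-0$.

Together with (6), this shows that $H^i(C_\emptyset)$ injects into $H^i(Z-0,\operatorname{holim}F_S)$ for $i<a/2-1$. That map factors through $\operatorname{holim}C_S$. Hence
$$H^i(C_\emptyset)\hookrightarrow H^i\Big(\operatorname*{holim}_{\#S\ge a}C_S\Big)\qquad(i<a/2-1).\tag{7}$$

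**Step 4: symmetry.** The map (7) does not involve the points $t_j$. It is equivariant for the group $\mathfrak S_{3a}$ permuting the coordinates of $\mathbb A^{3a}$, and this group acts trivially on the source. The target is computed by an equivariant spectral sequence with
$$E_1^{e,j}=\bigoplus_{S^0\subsetneq\dots\subsetneq S^e,\ \#S^0\ge a}H^j(C_{S^e}).$$
The stabilizer of each chain contains $\mathfrak S(S_0)$ for any $a$-element subset $S_0\subset S^0$. By Proposition 4.1, $E_1^{e,j}$ has no $\mathfrak S_{3a}$-invariants for $j\le a/C_1-3$.

It follows that $H^i(C_\emptyset)=0$ for $i<\min(a/2-1,\,a/C_1-3)$. Since $a$ is proportional to $d$, the theorem follows. ∎

## 7. Betti numbers

Write $\mathbf b(\cdot)$ for the sum of the compactly supported Betti numbers.

**Proposition 7.1.** *We have $\mathbf b(X),\ \mathbf b(\widehat Y)\le C^d$.*

*Proof.* A closed subset of $\mathbb A^u$ defined by $v$ equations of degree at most $w$ has $\mathbf b\le3(w+2)^{u+v}$ [K1, Theorem 12]. Call a variety *small* if it has a stratification into $d^{O(1)}$ pieces, each universally homeomorphic to such a set with $u,v=O(d)$ and $w=O(1)$. Small varieties have $\mathbf b\le C^d$.

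Start with boundedly many unknown polynomials in $t$ of degree $O(d)$, and form boundedly many sums, products and derivatives. Any locus given by identities, divisibilities and coprimality conditions among the results is small. To see this, stratify by the degrees of the polynomials and of their successive gcds. Then adjoin as unknowns the inverses of the leading coefficients, the gcds, the cofactors and the reduced Bézout coefficients. All of these are uniquely determined.

*Strata of $Y$.* Stratify $Y$ by the number of fibres of each singular mild type outside $\Sigma$. There are $d^{O(1)}$ strata. On each, adjoin the monic polynomials whose roots are the positions of the fibres of each type. Up to universal homeomorphism, the stratum becomes an affine variety $Y_\alpha\subset\mathbb A^{O(d)}$ defined by $O(d)$ equations of bounded degree. (The conditions and markings on $\Sigma$ add $O(d)$ variables and equations of bounded degree.) It is smooth, by independence of jets. This already bounds $\mathbf b(\widehat Y)$.

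*Hurwitz schemes.* Let $Y'$ be a linear section of $Y_\alpha$. Let $\delta$ be the monic squarefree polynomial with the same finite zeros as $\Delta$. Put $\mathcal G=M\rtimes\mathrm{SL}_2(\mathbb Z/n)$ and $r=\#\mathcal G$. The group $\mathcal G$ has trivial centre. So the connected tame $\mathcal G$-covers of $\mathbb P^1$, unramified outside $\infty$ and the zeros of $\delta$, form a separated étale $Y'$-scheme $\mathcal H(Y')$. We claim that $\mathbf b(\mathcal H(Y'))\le C^d$.

Such a cover is the spectrum of an algebra $\mathcal A\cong\mathcal O\oplus\bigoplus_{i=2}^r\mathcal O(-a_i)$, with $0<a_i=O(d)$ by Riemann–Hurwitz. Stratify by the $d^{O(1)}$ splitting types. Choosing an isomorphism with the split bundle gives a torsor over the stratum, under the automorphism group of that bundle. Its total space parametrizes the structure constants of the multiplication and the action, subject to these conditions:

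- The axioms of a commutative algebra with $\mathcal G$-action hold.
- Over $\mathbb A^1$, the determinant of $\mathcal A\otimes\mathcal A\to\prod_{\mathcal G}\mathcal A$ divides $\delta^{r^2}$. This says that the cover is a torsor away from $\delta$.
- The Jacobian ideal, and the ideal generated by $(g-1)\mathcal A$ for each $g$ of order $p$, are unit ideals. This says that the cover is smooth and tame.

On each standard chart, the last conditions say that the maximal minors of certain matrices of bounded size have gcd $1$. So the total space is small.

The structure group is a product of general linear groups of total rank $r$, extended by a unipotent group. The quotient of the total space by a Borel subgroup is a flag bundle over the stratum. Unipotent quotients do not change $\mathbf b$. By the Gysin sequence, each quotient by $\mathbb G_m$ increases it by a factor of at most $O(d)$. This proves the claim.

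*The space $X$.* Sending a generic class to its affine monodromy cover defines a map $X|_{Y'}\to\mathcal H(Y')$. Its image is open and closed, since $X|_{Y'}$ is finite étale over $Y'$. Over its image the map is Galois, with group $(W\otimes H)\rtimes\mu$, where $\mu$ is the centre of $\mathrm{SL}_2(\mathbb Z/n)$. This group has order at most $C^d$ and prime to $p$. Euler characteristics are multiplicative for such covers [DL, §3], so $|\chi(X|_{Y'})|\le C^d$.

Take successive general hyperplane sections $Y''\subset Y'$ of $Y_\alpha$. The affine weak Lefschetz theorem [K2, 3.4.1] says that $H^i(X|_{Y'})\to H^i(X|_{Y''})$ is bijective for $i<\dim Y''$ and injective for $i=\dim Y''$. With Artin vanishing and Poincaré duality, this gives
$$\mathbf b(X|_{Y'})\le\mathbf b(X|_{Y''})+|\chi(X|_{Y'})|+|\chi(X|_{Y''})|.$$
Summing over the $O(d)$ sections and over the strata finishes the proof. ∎

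The last paragraph also gives $\mathbf b\le C^d$ for any étale double cover of a locally closed union of strata of $Y$.

## 8. Proof of Theorem A

Take $n$ to be the exponent of $H$ for the moment, and let $|\kappa|\le\varepsilon d$. The varieties $X$ and $\widehat Y$ are smooth of dimension $\dim Y$. By Theorem 2.4 and Poincaré duality, their compactly supported cohomology agrees, compatibly with Frobenius, in degrees at least $2\dim Y-\varepsilon d$. The trace formula, Deligne's bounds and Proposition 7.1 give
$$|\#X(\mathbb F_q)-\#\widehat Y(\mathbb F_q)|\le C^dq^{\dim Y-\varepsilon d/2}.\tag{8}$$
By Lemma 2.3,
$$\Big|\sum_{s\in Y_\kappa(\mathbb F_q)}\big(\#\mathrm{Surj}(\mathrm{Sel}_nE_s,H)-\#\mathrm{Sym}^2H\big)\Big|\le C^dq^{\dim Y_\kappa-\varepsilon d/2}.\tag{9}$$
This remains true for the general $n$ of Theorem A. Indeed, by Lemma 2.2 these curves have no $n$-torsion, so $(\mathrm{Sel}_nE_s)[n']=\mathrm{Sel}_{n'}E_s$ for $n'\mid n$.

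Every minimal $s\in P^\circ(\mathbb F_q)$ has a unique datum $\kappa$, and its number of markings depends only on $\kappa$. Non-mild types have codimension at least $5$, and there are boundedly many of each codimension. Hence
$$\sum_\kappa q^{\dim Y_\kappa-N}\ll\prod_v\big(1+O(q^{-5\deg v})\big)\ll1.$$
So the errors in (9), summed over all $|\kappa|\le\varepsilon d$, total at most $C^dq^{N-\varepsilon d/2}$.

The minimal equations not yet counted have $\rho>\varepsilon d-1$. By Lemma 2.1 there are at most $C^dq^{N-\varepsilon d/5}$ of them. For each, $\#\mathrm{Sel}_nE\le n^{O(d)}$, because Selmer classes are tame and unramified outside at most $12d$ geometric points. Their total contribution is therefore at most $C^dq^{N-\varepsilon d/5}$, after enlarging $C$.

Finally, there are $\gg q^N$ minimal equations with $\Delta\ne0$. Each isomorphism class is represented by $(q-1)/2$ of them, except when $j=0$ or $1728$. Those classes lie outside $P^\circ$ and have at least $(q-1)/6$ representatives. Theorem A follows, with $\eta=\varepsilon/5$. ∎

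## 9. Proof of Theorem B

Write $o(1)$ for a quantity tending to zero as $q,d\to\infty$. Take the datum $\Sigma=\{\infty\}$ with type $\mathrm I_0$, so that $Y$ is open in $P$ and $W=0$. Let $U\subset Y$ be the locus of smooth Weierstrass surfaces, that is, those whose singular fibres have type $\mathrm I_1$ or $\mathrm{II}$.

A singular point above a place $v$ of degree at most $2d$ occurs with probability $O(q^{-2\deg v})$. One above a place of larger degree forces $s\notin P^\circ$. Bad reduction at $\infty$ has probability $1/q$. So $U(\mathbb F_q)$ has density $1-o(1)$.

Let $H=\mathbb Z/\ell$, for a prime $\ell\ge5$ different from $p$. For $s\in U(\mathbb F_q)$, the space $V_s$ is a nondegenerate orthogonal space of dimension $12d-4$. It is the reduction of the $\ell$-adic lattice on which Frobenius gives the $L$-function. Hence the root number is
$$w(E_s)=\det(\mathrm{Fr}\mid V_s)=(-1)^{\dim V_s^{\rm Fr}}=(-1)^{\dim\mathrm{Sel}_\ell E_s}.$$

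**Lemma 9.1.** *The average of $w(E_s)$ over $U(\mathbb F_q)$ is $o(1)$.*

*Proof.* Take $\ell\in\{5,7\}$. Let $\mathcal L$ be the rank one $\mathbb Q_\lambda$-sheaf given by the quadratic character $\det V$, and let $\jmath:U\to P$ be the inclusion.

Put $a=\lfloor d/100\rfloor$ and choose distinct $t_1,\dots,t_a\in k$. Consider the subspace where $\operatorname{ord}_{t_j}A\ge1$ and $\operatorname{ord}_{t_j}B\ge2$ for all $j$. As in §6, it contains a cone $Z$, cut out in $P$ by $N-a$ equations, such that every $z\in Z-0$ lies in $P^\circ$ and has $\operatorname{ord}_{t_j}A_z=1$ for some $j$.

At that $t_j$ the surface has an ordinary double point. The singular local surfaces form a smooth divisor in $\operatorname{Spec}R_{t_j}$. By the Picard–Lefschetz formula, $\mathcal W_{t_j}$ has rank one off this divisor, with monodromy $-1$. By (5), $\det V$ is locally the external product of the sheaves $\det\mathcal W_\omega$. The Künneth formula therefore shows that $R\jmath_*\mathcal L$ vanishes on $Z-0$.

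Step 2 of §6 now gives $H^i(U,\mathcal L)=0$ for $i<a$. By the last remark of §7 and the trace formula, the sum of the root numbers is at most $C^dq^{N-a/2}$ in absolute value. ∎

*Proof of (1).* By Theorem A, the average number of nonzero elements of $\mathrm{Sel}_\ell$ is $\ell+o(1)$. So the proportion with $\dim\mathrm{Sel}_\ell\ge2$ is at most $\ell/(\ell^2-1)+o(1)$.

The estimate (8) holds separately over each value of the cup square. Thus the average number of nonzero isotropic vectors in $V_s^{\rm Fr}$ is $1+o(1)$. Such vectors come in multiples of $\ell-1$, so they exist for a proportion at most $1/(\ell-1)+o(1)$.

For all other $s\in U(\mathbb F_q)$, the space $V_s^{\rm Fr}$ is zero or a nondegenerate line, so it splits off orthogonally. Then $1$ is at most a simple root of the characteristic polynomial of Frobenius modulo $\ell$, and the analytic rank is at most one.

We may take $\ell$ arbitrarily large, using whichever of two fixed large primes differs from $p$. With Lemma 9.1, this shows that analytic ranks $0$ and $1$ each have proportion $1/2+o(1)$. The Birch and Swinnerton-Dyer conjecture is known over function fields in analytic rank $0$ (Tate and Milne; see [KT]) and in analytic rank $1$ [Qi].

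Finally, $r\le2\ell^{r-2}$ for $r\ge2$. So curves of rank at least $2$ contribute at most $2(\ell+1)/\ell^2+o(1)$ to the average rank. This proves (1).

*Proof of (2).* Let $\mu$ be a subsequential limit of the distributions of $\dim\mathrm{Sel}_\ell$. Theorem A, the Gaussian binomial theorem and Lemma 9.1 give
$$\sum_r\mu(r)\ell^{jr}=\prod_{i=1}^j(1+\ell^i)\quad(j\ge0),\qquad\sum_r(-1)^r\mu(r)=0.$$
The Poonen–Rains distribution $\mu_0$ satisfies the same identities [PR, §2]. So the entire function $F(z)=\sum_r(\mu(r)-\mu_0(r))z^r$ vanishes at $-1,1,\ell,\ell^2,\dots$, and it is $O(\ell^{j(j+1)/2})$ on $|z|=\ell^j$. If $F\ne0$, Jensen's formula makes its maximum on that circle $\gg\ell^{j(j+1)/2+j}$, a contradiction. Hence $\mu=\mu_0$. ∎

## References

- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BKLPR] M. Bhargava, D. Kane, H. Lenstra, B. Poonen, E. Rains, *Modeling the distribution of ranks, Selmer groups, and Shafarevich–Tate groups of elliptic curves*, Camb. J. Math. 3 (2015).
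- [BS] M. Bhargava, A. Shankar, Ann. of Math. 181 (2015), 191–242 and 587–621; arXiv:1312.7333; arXiv:1312.7859.
- [BSS] M. Bhargava, A. Shankar, A. Swaminathan, *The second moment of the size of the 2-Selmer group of elliptic curves*, arXiv:2110.09063.
- [BSW] M. Bhargava, A. Shankar, X. Wang, *Geometry-of-numbers methods over global fields II*, arXiv:2604.16978.
- [dJ] A. J. de Jong, *Counting elliptic surfaces over finite fields*, Mosc. Math. J. 2 (2002).
- [DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).
- [EG] P. Etingof, M. Graña, *On rack cohomology*, J. Pure Appl. Algebra 177 (2003).
- [EL] J. Ellenberg, A. Landesman, *Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields*, arXiv:2310.16286.
- [EVW] J. Ellenberg, A. Venkatesh, C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016).
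- [GGGR] F. Gillibert, J. Gillibert, P. Gillibert, G. Ranieri, *Selmer groups are intersection of two direct summands of the adelic cohomology*, arXiv (2018).
- [Gr] A. Grothendieck, *Le groupe de Brauer III*, in Dix exposés sur la cohomologie des schémas (1968).
- [HLN] Q. P. Hồ, V. B. Lê Hùng, B. C. Ngô, *Average size of 2-Selmer groups of elliptic curves over function fields*, arXiv:1310.7963.
- [K1] N. Katz, *Sums of Betti numbers in arbitrary characteristic*, Finite Fields Appl. 7 (2001).
- [K2] N. Katz, *Affine cohomological transforms, perversity, and monodromy*, J. Amer. Math. Soc. 6 (1993).
- [KT] K. Kato, F. Trihan, *On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$*, Invent. Math. 153 (2003).
- [FLR] T. Feng, A. Landesman, E. Rains, *The geometric distribution of Selmer groups of elliptic curves over function fields*, arXiv:2003.07517.
- [La] A. Landesman, *The geometric average size of Selmer groups over function fields*, arXiv:1811.00966.
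- [LL1] A. Landesman, I. Levy, *The Cohen–Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces*, arXiv:2410.22210.
- [LL2] A. Landesman, I. Levy, *The stable homology of Hurwitz modules and applications*, arXiv:2510.02068.
- [Mc] D. McDuff, *Configuration spaces of positive and negative particles*, Topology 14 (1975).
- [PR] B. Poonen, E. Rains, *Random maximal isotropic subspaces and Selmer groups*, J. Amer. Math. Soc. 25 (2012).
- [Qi] C. Qiu, *The Gross–Zagier–Zhang formula over function fields*, Math. Ann. 384 (2022).
- [Sa] T. Saito, *The characteristic cycle and the singular support of a constructible sheaf*, Invent. Math. 207 (2017).
- [Se] G. Segal, *The topology of spaces of rational functions*, Acta Math. 143 (1979).
- [Sm] A. Smith, *The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture*, arXiv (2025).
- [Sp] T. A. Springer, *A purity result for fixed point varieties in flag manifolds*, J. Fac. Sci. Univ. Tokyo 31 (1984).
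- [Wo] M. M. Wood, *An algebraic lifting invariant of Ellenberg, Venkatesh, and Westerland*, Res. Math. Sci. 8 (2021).
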